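\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumptionCEN}{Assumption CEN}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
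\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Metastable flux sectors and deconfinement\\
in four-dimensional $U(N)$ lattice gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study Wilson's lattice gauge theory in dimension $d\ge4$ at a fixed weak
coupling. The gauge group is $U(N)$, or any closed connected subgroup containing
the unit scalars. We show that on a torus of side $L$, the configurations split
into metastable sectors of magnetic flux. Under Langevin dynamics these sectors
live for a time $\exp\{\Theta(\beta L^{d-3})\}$, and the spectral gap is
exponentially small. We also show that static charges in the determinant
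representation are not confined at zero temperature: their potential, defined
through Polyakov loops, is at most $C/\beta$ at all distances and in all large
volumes. This extends the deconfinement theorem of Guth and of Fr\"ohlich and
Spencer, in Polyakov's formulation, from $U(1)$ to $U(N)$. The proofs use
neither duality nor information on the $SU(N)$ part of the field at large
distances. The main new tool is an infrared bound for nonlinear observables.
\end{abstract}

\noindent{\small\emph{} \\
2020 \emph{Mathematics Subject Classification.}
81T25, 60K35 (primary), 82B26, 60J60 (secondary).}

\section{Introduction and informal statement of results}

Four-dimensional lattice gauge theory with group $U(1)$ has a Coulomb phase: at
weak coupling, two static charges can be separated at a bounded
cost~\cite{Gut80,FS82}. The group $U(N)$ contains a central copy of $U(1)$,
which one expects to behave in the same way. However, the classical proofs rest
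on abelian duality. For $N\ge2$, the determinant of the field interacts with an
$SU(N)$ field, whose behaviour at large distances is a major open
problem~\cite{Cha18}. To our knowledge, deconfinement at zero temperature has
remained unproved for the four-dimensional $U(N)$ theory with $N\ge2$.

The Coulomb phase also has a dynamical signature. Simulations on a torus get
trapped in states carrying a quantised magnetic flux~\cite{GJJ85}. We are not
aware of a proof of this phenomenon at fixed coupling and large volume, even for
$N=1$. This article treats both questions.

\paragraph*{Main results.}
The following statements are made precise in Sections~\ref{sec:setup}
and~\ref{sec:main}. The setting is as follows.
\begin{enumerate}
\item \textbf{Central circle:} the gauge group $G\subset U(N)$ contains all
scalar matrices of modulus $1$.
\item \textbf{Periodic lattice:} the lattice is a torus of dimension $d\ge4$,
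with even spatial side $L$ and even time extent $T\ge L$.
\item \textbf{Weak coupling:} the inverse coupling $\beta$ exceeds a constant
which depends on $d$ and $G$, but not on $L$ or $T$.
\end{enumerate}
When $T=L$, we assign a flux $n(U)\in\Z^{d(d-1)/2}$ to all configurations $U$
outside a set of exponentially small probability. The first two results say that
this flux is almost conserved.

\begin{proposition}[Proposition~\ref{prop:gap}]
The generator of the Langevin dynamics has at least $cL^{d(d-1)/4}$ eigenvalues
of modulus at most $\exp\{-c\beta L^{d-3}\}$.
\end{proposition}

\begin{theorem}[Theorem~\ref{thm:life}]
In equilibrium, the flux first changes at a time between
$\exp\{c\beta L^{d-3}\}$ and $\exp\{C\beta L^{d-3}\}$, except on an event of
exponentially small probability.
\end{theorem}

The third result concerns electric charges. Let $P_x$ be the determinant of the
holonomy along the time-like circle through the spatial point $x$.

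\begin{theorem}[Theorem~\ref{thm:deconf}]
One has $\E[P_x\overline{P_y}]\ge\e^{-CT/\beta}$ for all $x$ and $y$.
\end{theorem}

This is a perimeter law. At small $\beta$, the same quantity decays
exponentially in the area $T|x-y|$, so the theory has a deconfinement transition.

All three results start from the fact that magnetic monopoles form small
clusters. For the first two, we show that only a large cluster can change the
flux, and we move between sectors by multiplying the field by central phases.
For the third, we show that a charged state has low energy as soon as it is
stable under independent Gaussian noise of variance $1/\beta$ on the links. We
build such a state from the Coulomb field of the charges and a minimal pairing
of the monopoles. Its stability involves a variance with respect to the added
noise only. This is why no decay of correlations of the gauge field is needed.

\paragraph*{Related results.}
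Confinement at small $\beta$ was proved by Osterwalder and Seiler~\cite{OS78}.
For $U(1)$ in four dimensions, the perimeter law at large $\beta$ is due to
Guth~\cite{Gut80} and to Fr\"ohlich and Spencer~\cite{FS82}; see~\cite{GS23} for
finer estimates. For non-abelian groups, Borgs and Seiler~\cite{BS83} and
Tomboulis and Yaffe~\cite{TY85} proved deconfinement at high temperature, with a
threshold on $\beta$ that depends on the time extent $T$. Our threshold does
not, which allows us to take the zero-temperature limit $T\to\infty$.

A central circle has been used before to obtain bounds in the opposite
direction. Fr\"ohlich~\cite{Fro79} showed that the $U(N)$ theory confines when
the corresponding $U(1)$ theory does. In dimension three,
Chatterjee~\cite{Cha26} gives a short proof of logarithmic confinement for the
groups considered here, and the recent preprint~\cite{Tom26} obtains an area law.

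On the dynamical side, Shen, Zhu and Zhu~\cite{SZZ23} proved Poincar\'e and
logarithmic Sobolev inequalities, uniform in the volume, for $SO(N)$ and $SU(N)$
at small $\beta$. Slow mixing at large $\beta$ has recently been established for
$\Z_2$ gauge theories~\cite{SPKL26,Mal26,Tho26}. For continuous spins,
topological bottlenecks have been analysed in one-dimensional
chains~\cite{CS21,COS24}, as the temperature goes to zero.

Several of our ingredients are borrowed. Monopoles are defined as by DeGrand and
Toussaint~\cite{DT80}, and controlled by the chessboard estimate~\cite{FILS78}.
The bound on the cost of a central shift is Pfister's argument~\cite{Pfi81}.
Dressing a charge with its Coulomb field goes back to Dirac~\cite{Dir55}, and
the difficulty that monopoles cause for it is discussed by Fr\"ohlich and
Marchetti~\cite{FM99}. Minimal pairings and their analysis by clusters come from
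quantum error correction~\cite{DKLP02,KP13}. For linear observables,
Lemma~\ref{lem:IR} reduces to a bound of Fr\"ohlich, Simon and
Spencer~\cite{FSS76}.

\paragraph*{Structure of the paper.}
Section~\ref{sec:setup} defines the model, its monopoles and its flux sectors.
The results are stated in Section~\ref{sec:main}, and two consequences are drawn
in Section~\ref{sec:applic}. Section~\ref{sec:flux} proves the results on flux
sectors, and Section~\ref{sec:deconf}, which is independent of it, proves
deconfinement. The auxiliary statements of Section~\ref{sec:setup} are proved in
the appendix.

\section{Set-up and assumptions}\label{sec:setup}

Let $d\ge4$, let $T\ge L\ge4$ be even, and set
\[
 \Sigma=(\Z/L\Z)^{d-1},\qquad \Lambda=\Sigma\times(\Z/T\Z).
\]
The last coordinate is called time, and we identify $\Sigma$ with the slice at
time $0$. The letters $c,C$ denote positive constants that depend only on $d$
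and on the gauge group, and may change from line to line.

\subsection{Forms on a torus}

A \emph{$k$-cell} $(x,I)$ consists of a site $x$, its \emph{base point}, and a
set $I$ of $k$ directions. Links and plaquettes are the $1$-cells and $2$-cells.
A \emph{$k$-form} is a real function on $k$-cells, written
$\omega=\sum_I\omega(\cdot,I)\,\dd x_I$. We set
$\dd=\sum_i\dd x_i\wedge\nabla_i$, where $\nabla_i$ is the forward difference.
The scalar product and the norms $\|\cdot\|_p$ refer to counting measure, and
$\dd^*$ is the adjoint of $\dd$. The \emph{support} of $\omega$ is the set of
base points of the cells where it is nonzero. For a set $A$ of sites,
$\omega|_A$ equals $\omega$ on cells based in $A$, and $0$ elsewhere.

Distances between sites are measured in the maximum norm, and sites at distance
$1$ are called adjacent. The connected components of a set of sites are its
\emph{clusters}. The equation $\dd\omega=\omega'$ at a given cell involves only
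pairwise adjacent base points. Hence, if $X$ contains the supports of $\omega$
and $\omega'$, and $K$ is a union of clusters of $X$, then
\begin{equation}\label{eq:restrict}
 \dd\omega=\omega'\quad\Longrightarrow\quad \dd(\omega|_K)=\omega'|_K .
\end{equation}

On $(\Z/L\Z)^D$, the operator $\Delta=\dd\dd^*+\dd^*\dd$ acts on each component
as the nonnegative lattice Laplacian. We let $\Delta^{-1}$ vanish on constants.
Every form has the orthogonal decomposition
$\omega=\omega_{\rm h}+\omega_{\rm ex}+\omega_{\rm co}$, where $\omega_{\rm h}$
is the componentwise mean, $\omega_{\rm ex}=\dd\dd^*\Delta^{-1}\omega$ and
$\omega_{\rm co}=\dd^*\dd\Delta^{-1}\omega$. For $3\le D\le d$ the kernel of
$\Delta^{-1}$ is bounded uniformly in $L$, so that
\begin{equation}\label{eq:green}
 \|\omega_{\rm ex}\|_2^2=\langle\dd^*\omega,\Delta^{-1}\dd^*\omega\rangle
 \le C\|\dd^*\omega\|_1^2,\qquad
 \|\omega_{\rm co}\|_2^2\le C\|\dd\omega\|_1^2 .
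\end{equation}
We also need a quantitative form of the Poincar\'e lemma.

\begin{lemma}[Local primitives]\label{lem:fill}
Let $1\le k<D$. Let $\nu$ be a closed integer $k$-form on $(\Z/L\Z)^D$,
supported in a connected set $K$ of at most $s\le L/2$ sites of $(\Z/L\Z)^D$,
or of $\Lambda$ if $(\Z/L\Z)^D=\Sigma$. Then $\nu=\dd\lambda$, where $\lambda$
is an integer form supported within distance $s$ of every point of $K$, and
$\|\lambda\|_1\le Ds\|\nu\|_1$.
\end{lemma}

\subsection{Gauge theory and Langevin dynamics}

\begin{assumptionCEN}[Central circle]
The group $G$ is a closed connected subgroup of $U(N)$, and contains
$\e^{\ii\alpha}I$ for every real $\alpha$.
\end{assumptionCEN}

Matrices carry the real scalar product $\re\tr(AB^*)$, with norm $|\cdot|$. A
configuration $U$ assigns an element $U_e\in G$ to each link $e$, and $U_e^{-1}$
to the reversed link. Let $U_p$ be the ordered product around the plaquette $p$.
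The Wilson measure is
\[
 \mu(\dd U)=\frac1Z\,\e^{-\beta S(U)}\,\dd U,\qquad
 S(U)=\sum_p\bigl(N-\re\tr U_p\bigr),
\]
where $\dd U$ is the product of normalised Haar measures. The symbol $\E$
denotes expectation under $\mu$ and over any auxiliary randomness. For
$x\in\Sigma$, let $h_t(x)$ be the matrix on the link from $(x,t)$ to $(x,t+1)$.
The \emph{Polyakov loop} in the determinant representation is
\[
 P_x=\prod_{t=0}^{T-1}\det h_t(x).
\]
The \emph{Langevin dynamics} $(U_t)_{t\ge0}$ is the $\mu$-reversible diffusion
with Dirichlet form $\cD(f)=\E|\nabla f|^2$, where the gradient refers to the
product Riemannian metric. We denote its generator by $\cL$.

\subsection{Monopoles}

Given a $1$-form $\theta$, let $F$ be the $2$-form with values in $(-\pi,\pi]$
that is congruent to $\dd\theta$ modulo $2\pi$. The \emph{monopole form} is
\[
 m=\frac1{2\pi}\,\dd F .
\]
It is a closed integer $3$-form with $|m|\le3$. Both $F$ and $m$ depend only on
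$\theta$ modulo $2\pi$. Call $x+[0,1]^d$ the \emph{block} of $x$. Since a cube
has six faces, $x\notin\supp m$ whenever $|F_p|<\pi/3$ for all plaquettes $p$ of
this block.

For a configuration $U$ we take $\theta_e(U)=\arg\det U_e$. Let $r_x(U)$ be the
maximum of $|F_p|$ over the block of $x$, and let
$B_a(U)=\{x: r_x(U)\ge a\}$.

\begin{proposition}[Peierls bound]\label{prop:peierls}
If $\beta$ is large enough, the random set $\cB=B_{\pi/16}(U)$ satisfies
\begin{equation}\label{eq:peierls}
 \Prob\{A\subset\cB\}\le\e^{-c\beta|A|}\qquad\forall A\subset\Lambda .
\end{equation}
\end{proposition}

A given site $x$ belongs to at most $C^s$ connected sets of size $s$, and each
of them has $2^s$ subsets. Therefore, for any random set $\cB$
satisfying~\eqref{eq:peierls}, any constant $C_1\ge1$, and $\beta$ large enough,
\begin{equation}\label{eq:dense}
 \Prob\bigl\{\exists K\ni x\text{ connected}:\ |K|=s,\ |K\cap\cB|\ge s/C_1\bigr\}
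 \le\e^{-c\beta s}\qquad\forall s\ge1,
\end{equation}
where $c$ and the threshold on $\beta$ now also depend on $C_1$.

\subsection{Flux sectors}\label{ssec:sectors}

In this subsection $T=L$, and $M=\lfloor L^{d-3}/(2d)\rfloor$. Fix two
directions $i<j$, and let $Y=(\Z/L\Z)^{d-2}$ be the torus of the remaining
coordinates. Write the part of a form $\omega$ that contains both $\dd x_i$ and
$\dd x_j$ as $\dd x_i\wedge\dd x_j\wedge\omega'$. Let $\bar\omega$ be the form
on $Y$ obtained by summing $\omega'$ over $x_i$ and $x_j$. Then
$\overline{\dd\omega}=\dd\bar\omega$.

In particular, $\bar F/2\pi$ is an integer function on $Y$, with differential
$\bar m$. It measures the flux through each $(i,j)$-plane. Monopoles make it
depend on the plane, and the next lemma allows us to remove their contribution.

\begin{lemma}\label{lem:primitive}
Let $X\subset Y$ have at most $M$ sites. For each closed integer $1$-form $w$
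supported in $X$, there is a unique integer function $\Gamma[w]$ that vanishes
on more than half of $Y$ and satisfies $\dd\Gamma[w]=w$. The map $\Gamma$ is
additive on these forms.
\end{lemma}

\begin{definition}[Flux]
If every cluster $\cC$ of $\supp m$ has at most $M$ sites, we set
\begin{equation}\label{eq:flux}
 n_{ij}(U)=\frac{\bar F}{2\pi}-\sum_\cC\Gamma\bigl[\,\overline{m|_\cC}\,\bigr],
 \qquad n(U)=(n_{ij}(U))_{i<j}.
\end{equation}
\end{definition}

Each $m|_\cC$ is closed by~\eqref{eq:restrict}, so the definition makes sense.
The function $n_{ij}(U)$ on $Y$ has zero differential, and we identify it with
its constant integer value. Next, define
\[
 \rho(U)=\max_{\substack{A\text{ connected}\\|A|=M+1}}\ \min_{x\in A}r_x(U).
\]
Thus $\rho(U)<a$ if and only if all clusters of $B_a(U)$ have at most $M$ sites.
The function $\rho$ is $C$-Lipschitz, because each $|F_p|$ is. The flux is
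defined on the open set $\cG=\{\rho<\pi/4\}$, and the \emph{flux sectors} are
\[
 \cS_k=\{U\in\cG: n(U)=k\},\qquad k\in\Z^{d(d-1)/2}.
\]
They are gauge invariant, since they depend only on $F$. As
$|\Gamma[w]|\le\|w\|_1$, we have $|n_{ij}|\le CL^d$, so at most $L^C$ sectors
are nonempty.

\begin{lemma}[Variation of the flux]\label{lem:stable}
Let $U\in\cG$, and assume $F(U')\equiv F(U)+\omega$ modulo $2\pi$, where
$\omega$ is a closed $2$-form with $\|\omega\|_\infty\le\pi/12$. Then $n(U')$ is
defined, and $n_{ij}(U')=n_{ij}(U)+\bar\omega/2\pi$. In particular, $n$ is
locally constant on $\cG$.
\end{lemma}

\section{Main results}\label{sec:main}

From now on Assumption CEN is in force, and $\beta\ge\beta_0$ and $L\ge L_0$
unless stated otherwise. Here $\beta_0$ and $L_0$ are sufficiently large
constants, depending only on $d$ and $G$.

\begin{proposition}[Small eigenvalues]\label{prop:gap}
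Let $T=L$. The operator $-\cL$, acting on gauge-invariant functions, has at
least $cL^{d(d-1)/4}$ eigenvalues in $[0,\e^{-c\beta L^{d-3}}]$, counted with
multiplicity. In particular, its spectral gap is at most $\e^{-c\beta L^{d-3}}$.
\end{proposition}

The next result shows that $\beta L^{d-3}$ is the exact order of the barrier
between sectors. Let
\[
 \tau=\inf\bigl\{t\ge0: U_t\in\cG,\ n(U_t)\ne n(U_0)\bigr\},
\]
with $\tau=0$ if $U_0\notin\cG$.

\begin{theorem}[Lifetime of the flux]\label{thm:life}
Let $T=L$. If $U_0$ has law $\mu$, then
\[
 \Prob\Bigl\{\e^{c\beta L^{d-3}}\le\tau\le\e^{C\beta L^{d-3}}\Bigr\}
 \ge1-\e^{-c\beta L^{d-3}} .
\]
\end{theorem}

\begin{theorem}[Deconfinement]\label{thm:deconf}
For all even $T\ge L$ and all $x,y\in\Sigma$, the correlation
$\E[P_x\overline{P_y}]$ is real, and
\[
 \E\bigl[P_x\overline{P_y}\bigr]\ge\e^{-CT/\beta}.
\]
\end{theorem}

\begin{remark}[Scope of the results]
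Theorem~\ref{thm:deconf} establishes deconfinement according to Polyakov's
criterion. We do not prove a perimeter law for contractible rectangular Wilson
loops. For $G=U(N)$ with $N\ge2$ and $d=4$, charges in the fundamental
representation are still expected to be confined by the $SU(N)$ field. We also
do not claim a lower bound on the spectral gap of $\cL$, since there could be
other bottlenecks inside a sector.
\end{remark}

\section{Applications}\label{sec:applic}

\subsection{A deconfinement transition at zero temperature}

The potential between two opposite static charges is
\[
 \mathcal V_L(x,y)=-\lim_{T\to\infty}\frac1T\log\E\bigl[P_x\overline{P_y}\bigr].
\]
The limit is taken along even $T$, and exists in $[0,\infty]$
by~\eqref{eq:trace} below.

\begin{corollary}
For $\beta\ge\beta_0$, one has $\mathcal V_L(x,y)\le C/\beta$. For sufficiently
small $\beta>0$, one has $\mathcal V_L(x,y)\ge c|x-y|-C$. Both bounds are
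uniform in $L\ge L_0$.
\end{corollary}

\begin{proof}
The first bound follows from Theorem~\ref{thm:deconf}. The second is classical,
and we recall the argument of~\cite{DF80}. Write each time-like link as
$\e^{\ii\alpha_t(x)}h'_t(x)$, and integrate over both $\alpha$ and $h'$ with
Haar measure. This does not change the model. Given $h'$ and the spatial links,
the layers $\alpha_0,\dots,\alpha_{T-1}$ are independent. Each is a
rotation-invariant nearest-neighbour spin system, with interactions bounded by
$N\beta$. In particular $\e^{\ii N\alpha_t(x)}$ has mean zero. For small
$\beta$, Dobrushin's condition gives exponential decay of
covariances~\cite{Kun82}. Hence
$|\E[P_x\overline{P_y}]|\le(C\e^{-c|x-y|})^T$.
\end{proof}

\subsection{Freezing of Monte Carlo algorithms}

The conservation of flux is not specific to Langevin dynamics.

\begin{corollary}\label{cor:hmc}
Let $T=L$.
\begin{enumerate}
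\item Let $(X_t)_{t\ge0}$ be a process with absolutely continuous paths, such
that each $X_t$ has law $\mu$ and $\E|\dot X_t|^2\le a^2$ for almost all $t$.
Then $X$ stays in a single sector during $[0,t]$ with probability at least
$1-(1+at)\e^{-c\beta L^{d-3}}$.
\item If $d=4$, then $\mu(\cS_k)\le1-\e^{-C\beta}$ for every $k$, uniformly in
$L$.
\end{enumerate}
\end{corollary}

The proof is given in Section~\ref{ssec:hmc}. The first part covers kinetic
Langevin dynamics and Hamiltonian Monte Carlo with the exact flow, for which
$a^2=CL^d$. By the second part, a run confined to one sector in dimension four
misses a fraction of the measure that does not vanish as the volume grows.

\section{Proof of Proposition~\ref{prop:gap} and Theorem~\ref{thm:life}}
\label{sec:flux}

Throughout this section $T=L$. By~\eqref{eq:dense} with $C_1=1$,
\begin{equation}\label{eq:rho}
 \mu\{\rho\ge\pi/16\}\le L^d\e^{-c\beta(M+1)}\le\varepsilon_L:=\e^{-c_1\beta L^{d-3}}
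\end{equation}
for a constant $c_1>0$. Let $\psi=\min\{1,\max\{0,3-16\rho/\pi\}\}$. This
function is $C$-Lipschitz, equals $1$ on $\{\rho\le\pi/8\}$, and vanishes on
$\{\rho\ge3\pi/16\}$. Hence
\begin{equation}\label{eq:psi}
 \mu\{\psi<1\}\le\varepsilon_L,\qquad \cD(\psi)\le C\varepsilon_L .
\end{equation}

\subsection{Central shifts}

For a real $1$-form $A$, let $\e^{\ii A}U$ be the configuration
$(\e^{\ii A_e}U_e)_e$.

\begin{lemma}\label{lem:shift}
If $\dd A\equiv\omega$ modulo $2\pi$, then for every measurable $f\ge0$,
\[
 \bigl(\E f(\e^{\ii A}U)\bigr)^2\le\e^{N\beta\|\omega\|_2^2}\;\E f(U)^2 .
\]
\end{lemma}

\begin{proof}
Since scalars are central, the shift multiplies $U_p$ by $\e^{\ii\omega_p}$.
Therefore
\[
 S(\e^{\ii A}U)+S(\e^{-\ii A}U)-2S(U)=\sum_p2(1-\cos\omega_p)\re\tr U_p
 \le N\|\omega\|_2^2 .
\]
The law of $\e^{\ii A}U$ has density
$q(U)=\e^{-\beta[S(\e^{-\ii A}U)-S(U)]}$ with respect to $\mu$. By invariance of
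Haar measure,
\[
 \E q^2=\frac1Z\int\e^{-\beta[2S(U)-S(\e^{\ii A}U)]}\,\dd U
 \le\frac{\e^{N\beta\|\omega\|_2^2}}Z\int\e^{-\beta S(\e^{-\ii A}U)}\,\dd U
 =\e^{N\beta\|\omega\|_2^2}.
\]
The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

The next lemma inserts flux by creating two opposite monopoles and moving one of
them around the torus.

\begin{lemma}\label{lem:path}
For each $i<j$, there is a continuous, piecewise linear path
$(A_s)_{0\le s\le L}$ of $1$-forms, with $A_0=0$ and $\|\dot A_s\|_2\le L^C$,
such that $\dd A_s\equiv\omega_s$ modulo $2\pi$, where
\[
 \|\omega_s\|_2^2\le CL^{d-3},\qquad
 \omega_L=\frac{2\pi}{L^2}\,\dd x_i\wedge\dd x_j .
\]
\end{lemma}

\begin{proof}
Take $(i,j)=(1,2)$, and work first on $(\Z/L\Z)^3$. Define a $2$-form $\sigma_s$
by
\[
 \sigma_s\bigl((0,0,x_3),\{1,2\}\bigr)=\min\{1,\max\{0,s-x_3\}\},
 \qquad 0\le x_3\le L-1,
\]
all other entries being zero. Set $A_s=-2\pi\,\dd^*\Delta^{-1}\sigma_s$. Then
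\[
 \dd A_s=2\pi\bigl[(\sigma_s)_{\rm h}+(\sigma_s)_{\rm co}\bigr]-2\pi\sigma_s .
\]
Define $\omega_s$ by replacing the last $\sigma_s$ with its fractional part,
which is nonzero on at most one plaquette. We have
$\|(\sigma_s)_{\rm h}\|_2^2=s^2/L^3\le1$ and $\|\dd\sigma_s\|_1\le2$, so
$\|\omega_s\|_2\le C$ by~\eqref{eq:green}. The form $\sigma_L$ is closed and
integer, so $\omega_L=2\pi(\sigma_L)_{\rm h}$ has the stated value. Moreover,
$\|\dot\sigma_s\|_2=1$ gives $\|\dot A_s\|_2\le CL$. Finally, extend these forms
to $\Lambda$ so that they do not depend on $x_4,\dots,x_d$. This multiplies
squared norms by $L^{d-3}$.
\end{proof}

Let $k\in\Z^{d(d-1)/2}$ satisfy $\|k\|_2^2\le L$. An integer combination of the
endpoints $A_L$ gives a $1$-form $A^k$ such that, modulo $2\pi$,
\[
 \dd A^k\equiv\omega^k:=\frac{2\pi}{L^2}\sum_{i<j}k_{ij}\,\dd x_i\wedge\dd x_j .
\]
The shift by $A^k$ changes $F$ by $N\omega^k$ modulo $2\pi$, and
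$\|N\omega^k\|_\infty\le\pi/16$ because $L\ge L_0$. By Lemma~\ref{lem:stable},
\begin{equation}\label{eq:move}
 U\in\cS_l\cap\{\rho<\pi/16\}\quad\Longrightarrow\quad
 \e^{\ii A^k}U\in\cS_{l+Nk}\cap\{\rho<\pi/8\}.
\end{equation}
Lemma~\ref{lem:shift} then yields
\begin{equation}\label{eq:weights}
 \mu\bigl(\cS_{l+Nk}\cap\{\rho<\pi/8\}\bigr)\ge
 \e^{-4\pi^2N\beta\|k\|_2^2L^{d-4}}\,
 \mu\bigl(\cS_l\cap\{\rho<\pi/16\}\bigr)^2 .
\end{equation}

\subsection{Small eigenvalues}

Since at most $L^C$ sectors are nonempty, \eqref{eq:rho} provides an $l$ such
that $\mu(\cS_l\cap\{\rho<\pi/16\})\ge L^{-C}$. Choose $c_2\in(0,1]$ with
$4\pi^2Nc_2\le c_1/2$, and set
\[
 f_k=\psi\,\one_{\cS_{l+Nk}},\qquad \|k\|_2^2\le c_2L .
\]
The function $\psi$ has compact support in $\cG$, where $n$ is locally constant.
The $f_k$ are therefore Lipschitz and have disjoint supports. They are also
gauge invariant. By~\eqref{eq:psi} and~\eqref{eq:weights},
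\[
 \frac{\cD(f_k)}{\E f_k^2}\le CL^{C}\,\varepsilon_L\,\e^{c_1\beta L^{d-3}/2}
 \le\e^{-c\beta L^{d-3}} .
\]
The same bound holds on their linear span, whose dimension is at least
$cL^{d(d-1)/4}$. Proposition~\ref{prop:gap} follows from the min-max principle.
\qed

\subsection{Lifetime of the flux}

We use the following standard fact on equilibrium potentials
\cite[Sects.~2.1 and~4.2]{FOT}. Let $\tau_O$ be the hitting time of an open set
$O$, and let $t>0$. Then
\[
 v_O(U)=\E\bigl[\e^{-\tau_O/t}\bigm|U_0=U\bigr]
\]
belongs to $H^1$, equals $1$ on $O$, and minimises $\E v^2+t\,\cD(v)$ among the
$v\in H^1$ satisfying $v\ge1$ on $O$.

\paragraph*{Lower bound.}
Take $O=\{\rho>3\pi/16\}$. Before $\tau_O$ the path stays in $\cG$, hence in one
sector, so $\tau\ge\tau_O$. Comparing $v_O$ with $1-\psi$, we obtain
\[
 \Prob\{\tau\le t\}\le\e\,\E v_O
 \le\e\bigl(\E(1-\psi)^2+t\,\cD(\psi)\bigr)^{1/2}
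 \le C\sqrt{(1+t)\varepsilon_L}\,.
\]
It suffices to take $t=\varepsilon_L^{-1/2}$.

\paragraph*{Upper bound.}
Fix $l$, and let $v=v_O$ for the open set $O=\cG\setminus\cS_l$. Comparison with
the constant function $1$ gives $\cD(v)\le1/t$. Let $(A_s)$ be the path of
Lemma~\ref{lem:path} for $(i,j)=(1,2)$. If $U\in\cS_l$ and $\rho(U)<\pi/16$,
then $v(\e^{\ii A_L}U)=1$ by~\eqref{eq:move}. Moreover, $\tau=\tau_O$ when
$U_0\in\cS_l$. Hence
\begin{align*}
 (1-\e^{-1})\,\Prob\bigl\{U_0\in\cS_l,\ \rho(U_0)<\tfrac\pi{16},\ \tau>t\bigr\}
 &\le\E\bigl|v(\e^{\ii A_L}U)-v(U)\bigr|\\
 &\le\sqrt N\int_0^L\|\dot A_s\|_2\;\E|\nabla v|(\e^{\ii A_s}U)\,\dd s\\
 &\le L^C\e^{C\beta L^{d-3}}\,t^{-1/2}.
\end{align*}
The second inequality holds for smooth functions, and extends to $H^1$ by
density. The third one uses Lemmas~\ref{lem:shift} and~\ref{lem:path}. Summing
over the nonempty sectors gives
\[
 \Prob\{\tau>t\}\le\varepsilon_L+L^C\e^{C\beta L^{d-3}}t^{-1/2}.
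\]
Taking $t=\e^{C'\beta L^{d-3}}$ with $C'$ large proves Theorem~\ref{thm:life}.
\qed

\subsection{Proof of Corollary~\ref{cor:hmc}}\label{ssec:hmc}

If $X$ does not stay in a single sector during $[0,t]$, then either
$\psi(X_0)<1$, or $\psi(X_s)$ goes from $1$ to $0$ during this interval. The
probability of this event is at most
\[
 \varepsilon_L+\int_0^t\E\Bigl|\frac{\dd}{\dd s}\psi(X_s)\Bigr|\,\dd s
 \le\varepsilon_L+C\int_0^t\E\bigl[|\dot X_s|\,\one_{\{\rho(X_s)\ge\pi/8\}}\bigr]\dd s
 \le\varepsilon_L+Cat\sqrt{\varepsilon_L}\,.
\]
For the second part, we may assume $\mu(\cS_l)\ge1/2$. Then~\eqref{eq:rho}
and~\eqref{eq:weights}, with $d=4$ and $\|k\|_2=1$, show that another sector has
probability at least $\e^{-4\pi^2N\beta}/16$.
\qed

\section{Proof of Theorem~\ref{thm:deconf}}\label{sec:deconf}

\subsection{Transfer operators}

Let $\cH$ be the Euclidean space of all assignments of a complex $N\times N$
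matrix to each link of $\Sigma$. A gauge transformation $h\in G^\Sigma$ acts on
$\cH$ by the linear isometry
\[
 (h\cdot v)_e=h(z)\,v_e\,h(z')^{-1},\qquad e=(z,z').
\]
Denote by $V_t\in\cH$ the spatial links of $U$ at time $t$, and set
$\kappa(v,w)=\e^{-\beta|v-w|^2/2}$. For unitary matrices,
$N-\re\tr(AB^*)=\frac12|A-B|^2$. Hence
\[
 \e^{-\beta S(U)}=\prod_{t=0}^{T-1}b(V_t)\,\kappa(V_t,h_t\cdot V_{t+1})\,b(V_{t+1}),
\]
where $b(V)^2$ is the gauge-invariant weight of the plaquettes in one slice.

Fix $x,y\in\Sigma$, and let $\chi(h)=\det h(x)\,\overline{\det h(y)}$. On the
$L^2$ space of $G$-valued slice configurations, consider the operators with
kernels
\[
 \cT(V,W)=b(V)b(W)\int\kappa(V,h\cdot W)\,\dd h,\qquad
 \cT_\chi(V,W)=b(V)b(W)\int\kappa(V,h\cdot W)\chi(h)\,\dd h .
\]
Both are Hilbert--Schmidt, and the substitution $h\mapsto h^{-1}$ shows that
they are self-adjoint. The kernel $\cT$ is gauge invariant in each argument. It
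is also positive semidefinite, because $\kappa$ is, and because the integral in
its definition equals $\iint\kappa(h'\cdot V,h\cdot W)\,\dd h\,\dd h'$. Since
$P_x\overline{P_y}=\prod_t\chi(h_t)$ and $T$ is even,
\begin{equation}\label{eq:trace}
 \E\bigl[P_x\overline{P_y}\bigr]=\frac{\Tr\cT_\chi^T}{\Tr\cT^T}
 =\biggl(\frac{\|\cT_\chi\|_T}{\|\cT\|_T}\biggr)^T,
\end{equation}
where $\|\cdot\|_T$ is the Schatten norm of order $T$.

From now on, $(V,W)$ denotes the random pair $(V_0,h_0\cdot V_1)$. By gauge
invariance of $b$ and $\cT$, its density with respect to Haar measure is
\begin{equation}\label{eq:pair}
 \kappa(v,w)R(v,w),\qquad
 R(v,w)=\frac{b(v)\,\cT^{T-1}(v,w)\,b(w)}{\Tr\cT^T}.
\end{equation}
The kernel $R$ is continuous, symmetric and positive semidefinite. In
particular, $V$ and $W$ have the same law.

Call a function $\Phi$ on $\cH$ \emph{charged} if
$\Phi(h\cdot v)=\chi(h)\Phi(v)$ for all $h$ and $v$.

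\begin{lemma}\label{lem:var}
If $\Phi$ is measurable and charged, and $|\Phi|\le1$, then
\[
 \E\bigl[P_x\overline{P_y}\bigr]\ge\bigl|\E[\overline{\Phi(V)}\Phi(W)]\bigr|^T .
\]
\end{lemma}

\begin{proof}
Regard $\Phi$ as a multiplication operator, of norm at most $1$. Since
$\Phi(W)=\chi(h_0)\Phi(V_1)$, H\"older's inequality for Schatten norms gives
\[
 \bigl|\E[\overline{\Phi(V)}\Phi(W)]\bigr|
 =\frac{|\Tr(\overline\Phi\,\cT_\chi\,\Phi\,\cT^{T-1})|}{\Tr\cT^T}
 \le\frac{\|\cT_\chi\|_T}{\|\cT\|_T}.
\]
The claim follows from~\eqref{eq:trace}.
\end{proof}

\subsection{A nonlinear infrared bound}

Let $\xi$ be a centred Gaussian vector in $\cH$ with covariance $\beta^{-1}I$,
independent of $U$. We write $\E_\xi$ for the expectation over $\xi$ alone.

\begin{lemma}\label{lem:IR}
Let $\varphi:\cH\to\C$ be bounded and measurable, and let
$\Phi(v)=\E_\xi\varphi(v+\xi)$. Then
\[
 \E|\Phi(V)-\Phi(W)|^2\le\eta(\varphi):=\E|\varphi(V+\xi)-\Phi(V)|^2 .
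\]
\end{lemma}

\begin{proof}
By treating real and imaginary parts separately, we may assume that $\varphi$ is
real. For $v\in\cH$, set
\[
 u_v(\xi)=\bigl(\varphi(\xi-v)-\Phi(v)\bigr)\,
 \e^{\beta\langle v,\xi\rangle-\beta|v|^2}.
\]
Completing the square shows that for any bounded measurable $f$,
\[
 \E_\xi\bigl[f(\xi)\,\e^{\beta\langle v+w,\xi\rangle-\beta|v|^2-\beta|w|^2}\bigr]
 =\kappa(v,w)\,\E_\xi f(\xi+v+w).
\]
It follows that
\begin{align*}
 \E_\xi[u_vu_w]
 &=\kappa(v,w)\,\E_\xi\bigl[(\varphi(w+\xi)-\Phi(v))(\varphi(v+\xi)-\Phi(w))\bigr]\\
 &=\kappa(v,w)\Bigl[\Cov_\xi\bigl(\varphi(v+\xi),\varphi(w+\xi)\bigr)
   -\bigl(\Phi(v)-\Phi(w)\bigr)^2\Bigr].
\end{align*}
Since $R$ is positive semidefinite,
$\iint u_v(\xi)u_w(\xi)R(v,w)\,\dd v\,\dd w\ge0$ for each $\xi$. Averaging over
$\xi$ and using~\eqref{eq:pair}, we get
\[
 \E\bigl(\Phi(V)-\Phi(W)\bigr)^2
 \le\E\Cov_\xi\bigl(\varphi(V+\xi),\varphi(W+\xi)\bigr).
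\]
A covariance is at most the average of the two variances, and here each variance
has expectation $\eta(\varphi)$.
\end{proof}

Suppose that $\varphi$ is charged and has modulus $1$ almost everywhere. Then
$\Phi$ is charged as well, because gauge transformations preserve the law of
$\xi$. Moreover $|\Phi|\le1$ and $\E|\Phi(V)|^2=1-\eta(\varphi)$. By
Lemma~\ref{lem:IR},
\begin{equation}\label{eq:reduce}
 \re\E\bigl[\overline{\Phi(V)}\Phi(W)\bigr]
 =\E|\Phi(V)|^2-\tfrac12\E|\Phi(V)-\Phi(W)|^2\ge1-\tfrac32\eta(\varphi).
\end{equation}
In view of Lemma~\ref{lem:var}, it remains to find such a $\varphi$ with
$\eta(\varphi)\le C/\beta$.

\subsection{The dressed pair of charges}

Let $J$ be the integer $1$-form on $\Sigma$ that describes a shortest lattice
path from $x$ to $y$. Decompose it as
\[
 J=\cE+\dd^*g,\qquad \cE=J_{\rm h}+J_{\rm ex},\qquad g=\dd\Delta^{-1}J .
\]
The form $\cE$ is the Coulomb field of the two charges. We have
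$\|\dd^*J\|_1\le2$ and $\|J_{\rm h}\|_2^2\le CL^2/L^{d-1}$. Since $\Sigma$ has
dimension at least $3$, \eqref{eq:green} gives
\begin{equation}\label{eq:coulomb}
 \|\cE\|_2^2\le C
\end{equation}
uniformly in $x$, $y$ and $L$.

To each plaquette $p$ of $\Sigma$ assign a weight $w_p\in[1,2]$, in such a way
that the weights are linearly independent over the rationals. Let $\theta$ be a
$1$-form on $\Sigma$, with associated forms $F$ and $m$. Among the integer
$2$-forms $D$ on $\Sigma$ with $\dd D=m$, let $D(m)$ be the one of least
\emph{cost} $\sum_pw_p|D_p|$.

A minimiser exists, since $(F-\dd\theta)/2\pi$ is admissible. It is also unique.
Indeed, two minimisers have the same absolute values, by linear independence. If
they were different, their average would be an admissible integer form of
smaller cost.

If all matrices of $v\in\cH$ are invertible, take $\theta_e=\arg\det v_e$ and
define
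\begin{equation}\label{eq:phi}
 \varphi(v)=\exp\bigl\{\ii\langle\theta,J\rangle
 -\ii\langle F-2\pi D(m),g\rangle\bigr\}.
\end{equation}
On the remaining null set, let $\varphi=0$. As $J$ is integer, $\varphi$ depends
only on $\theta$ modulo $2\pi$. A gauge transformation leaves $F$ unchanged and
multiplies $\e^{\ii\langle\theta,J\rangle}$ by $\chi(h)$. Hence $\varphi$ is
charged.

\subsection{Stability under noise}

Let $\xi'$ be an independent copy of $\xi$. For a link $e$ of $\Sigma$, let
$\xi^e$ be obtained from $\xi$ by replacing $\xi_e$ with $\xi'_e$. The
Efron--Stein inequality, applied conditionally on $U$, gives
\begin{equation}\label{eq:ES}
 \eta(\varphi)\le\frac12\sum_e\E\bigl|\varphi(V+\xi)-\varphi(V+\xi^e)\bigr|^2 .
\end{equation}
Set $\zeta_e=\arg\det(I+V_e^{-1}\xi_e)\in(-\pi,\pi]$, and define $\zeta'_e$ in
the same way from $\xi'$. Because $V_e$ is unitary, these variables are
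independent, identically distributed, and independent of $U$. The bound
$|\zeta_e|\le C|\xi_e|$ yields
\begin{equation}\label{eq:zeta}
 \E\zeta_e^2\le C/\beta,\qquad \Prob\{|\zeta_e|\ge\pi/32\}\le\e^{-c\beta}.
\end{equation}
We extend $\zeta$ and $\zeta'$ by zero to all links of $\Lambda$.

Let $\cB\subset\Lambda$ be the union of $B_{\pi/16}(U)$ and of the set $\cB'$ of
sites whose block contains a link with $\max\{|\zeta|,|\zeta'|\}\ge\pi/32$.
Distinct sites whose coordinates have the same parities have disjoint blocks, so
$\cB'$ satisfies~\eqref{eq:peierls} by~\eqref{eq:zeta}. Since $\cB'$ is
independent of $U$, summing over the $2^{|A|}$ ways of splitting a set $A$ shows
that $\cB$ satisfies~\eqref{eq:peierls} too.

Now fix $e$, and consider the $1$-forms on $\Lambda$ given by
\[
 \theta=\theta(U)+\zeta,\qquad \theta'=\theta+\delta\one_e,\qquad
 \delta=\zeta'_e-\zeta_e .
\]
Let $F,m$ and $F',m'$ be the associated forms on $\Lambda$. A subscript $\Sigma$
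denotes restriction to the cells of $\Sigma$. The forms $\theta_\Sigma$ and
$\theta'_\Sigma$ are the ones entering $\varphi(V+\xi)$ and $\varphi(V+\xi^e)$.
Put $D=D(m_\Sigma)$ and $D'=D(m'_\Sigma)$. The relation
\begin{equation}\label{eq:nu}
 (F'_\Sigma-2\pi D')-(F_\Sigma-2\pi D)=\delta\,\dd\one_e+2\pi\nu
\end{equation}
defines a closed integer $2$-form $\nu$ on $\Sigma$. The next lemma shows that
$\nu$ is localised near $e$.

\begin{lemma}\label{lem:local}
There is a constant $C_1\ge1$ with the following property. Assume that every
cluster of $\cB$ meeting $\Sigma$ has fewer than $T$ sites. Then either $\nu=0$,
or $\nu$ is supported in a connected set $K\subset\Lambda$ that contains a site
within distance $1$ of the base point of $e$, and satisfies
\[
 |K|\le C_1|K\cap\cB|,\qquad \|\nu\|_1\le C_1|K| .
\]
\end{lemma}

\begin{proof}
Let $\nu_0=(F'_\Sigma-F_\Sigma-\delta\,\dd\one_e)/2\pi$. Then
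$\dd\nu_0=m'_\Sigma-m_\Sigma$ and $\nu=\nu_0+D-D'$. The form $\nu_0$ vanishes on
plaquettes not containing $e$, and $\|\nu_0\|_1\le C$.

On the block of a site outside $\cB$, the noise changes each plaquette angle of
$U$ by less than $\pi/8$. The resulting angles are smaller than
$3\pi/16<\pi/3$ in modulus, so no reduction modulo $2\pi$ occurs. Consequently
$m$, $m'$ and $\nu_0$ are supported in $\cB$.

If $\nu_0=0$, then $D=D'$ and $\nu=0$. Otherwise, set
$X=\cB\cup\supp D\cup\supp D'$. The base points of the plaquettes containing $e$
are pairwise adjacent, so $\supp\nu_0$ lies in a single cluster $K$ of $X$.
Write $K^c=X\setminus K$. By~\eqref{eq:restrict},
\[
 \dd(D|_{K^c})=m_\Sigma|_{K^c}=m'_\Sigma|_{K^c}=\dd(D'|_{K^c}).
\]
Exchanging the parts of $D$ and $D'$ in $K^c$ thus produces two admissible forms
with the same total cost. Both must be minimisers, so $D=D'$ on $K^c$ by
uniqueness. Hence $\nu$ is supported in $K$.

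To bound $D|_K$, we build a competitor from the monopole world lines. Let
$\cC\subset K$ be a cluster of $\cB$ that meets $\Sigma$. At time $t$, write
$m|_\cC=a_t+\dd x_d\wedge a'_t$, where $a_t$ and $a'_t$ are spatial forms. Since
$m|_\cC$ is closed, $a_{t+1}-a_t=\dd a'_t$. As $|\cC|<T$, there is a time $t_0$
at which $\cC$ has no site. Therefore
\[
 a_0=-\dd\sum_{0\le t<t_0}a'_t .
\]
Summing over $\cC$, we obtain an integer $2$-form $Q$ on $\Sigma$ with
\[
 \dd Q=m_\Sigma|_K,\qquad \|Q\|_1\le\bigl\|m|_K\bigr\|_1\le C|K\cap\cB| .
\]
The form $Q+D|_{K^c}$ is admissible for $m_\Sigma$, so minimality gives
$\|D|_K\|_1\le2\|Q\|_1\le C|K\cap\cB|$. The same bound holds for $D'$. Every
site of $K\setminus\cB$ carries a nonzero entry of $D$ or $D'$, and both
estimates follow.
\end{proof}

\begin{proposition}\label{prop:eta}
The function~\eqref{eq:phi} satisfies $\eta(\varphi)\le C/\beta$.
\end{proposition}

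\begin{proof}
Let $\cA$ be the event that no connected set $K$ meeting $\Sigma$ satisfies both
$|K|>L/2$ and $|K|\le C_1|K\cap\cB|$. By~\eqref{eq:dense},
\[
 \Prob(\cA^c)\le CL^{d-1}\e^{-c\beta L}.
\]
On $\cA$, Lemma~\ref{lem:local} applies. Let $s_e=|K|\le L/2$ be the size of the
set it provides, with $s_e=0$ if $\nu=0$. Again by~\eqref{eq:dense},
\[
 \Prob(\cA\cap\{s_e=s\})\le C\e^{-c\beta s}\qquad\forall s\ge1 .
\]
Since $\nu$ has degree $2<d-1$, Lemma~\ref{lem:fill} gives $\nu=\dd\lambda$ on
$\cA$. Here $\lambda$ is an integer $1$-form supported within distance $s_e+1$
of the base point of $e$, and $\|\lambda\|_1\le Cs_e^2$.

By~\eqref{eq:phi} and~\eqref{eq:nu}, the phases of $\varphi(V+\xi^e)$ and
$\varphi(V+\xi)$ differ by
\begin{align*}
 \delta J_e-\langle\dd(\delta\one_e+2\pi\lambda),g\rangle
 &=\delta J_e-\langle\delta\one_e+2\pi\lambda,J-\cE\rangle\\
 &\equiv\delta\,\cE_e+2\pi\langle\lambda,\cE\rangle\pmod{2\pi},
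\end{align*}
because $\langle\lambda,J\rangle$ is an integer. The path $J$ has thus
disappeared, and only the Coulomb field remains. Let $|e'-e|$ be the distance
between the base points of two links. Using~\eqref{eq:zeta}, we find
\[
 \E\bigl|\varphi(V+\xi)-\varphi(V+\xi^e)\bigr|^2
 \le\frac C\beta\,\cE_e^2
 +C\sum_{s\ge1}s^4\e^{-c\beta s}\sum_{e':\,|e'-e|\le s+1}\cE_{e'}^2
 +4\,\Prob(\cA^c).
\]
Inserting this in~\eqref{eq:ES} and using~\eqref{eq:coulomb} gives
\[
 \eta(\varphi)\le C\Bigl(\frac1\beta+\sum_{s\ge1}s^{d+3}\e^{-c\beta s}\Bigr)
 \|\cE\|_2^2+CL^{2d-2}\e^{-c\beta L}\le\frac C\beta .\qedhere
\]
\end{proof}

Lemma~\ref{lem:var}, \eqref{eq:reduce} and Proposition~\ref{prop:eta} yield
$\E[P_x\overline{P_y}]\ge(1-C/\beta)^T$. For $\beta\ge\beta_0$, this is at least
$\e^{-2CT/\beta}$, which proves Theorem~\ref{thm:deconf}.
\qed

\appendix

\section{Proofs for Section~\ref{sec:setup}}

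\subsection{Proof of Lemma~\ref{lem:fill}}

The projection of $K$ on each of the $D$ axes is an arc $[a_i,b_i]$ of at most
$s\le L/2$ points. We may therefore regard $\nu$ as a closed form on $\Z^D$,
supported in the box $\prod_i[a_i,b_i]$. For a finitely supported function $f$
of $x_i$, let
\[
 p_if=\Bigl(\sum_zf(z)\Bigr)\one_{\{a_i\}},\qquad
 H_if(x_i)=\sum_{z<x_i}(f-p_if)(z).
\]
Write a form as $\omega=\alpha+\dd x_i\wedge\alpha'$, where $\alpha$ and
$\alpha'$ do not contain $\dd x_i$, and set $H_i\omega=H_i\alpha'$ and
$p_i\omega=\dd x_i\wedge p_i\alpha'$. On functions, $\nabla_iH_i=1-p_i$ and
$H_i\nabla_i=1$. On forms, this gives
\[
 \dd H_i+H_i\dd=1-p_i .
\]
In particular, $p_i$ preserves closed forms. Both operators preserve integer
forms supported in the box, and on such forms their $\ell^1$ norms satisfy
$\|p_i\|\le1$ and $\|H_i\|\le s$. Finally, $p_D\cdots p_1\nu=0$ because $k<D$.
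Hence $\lambda=\sum_{i=1}^DH_i\,p_{i-1}\cdots p_1\nu$ has the required
properties.
\qed

\subsection{Proof of Proposition~\ref{prop:peierls}}

Two opposite coordinate hyperplanes through sites split $\Lambda$ into two closed
halves, and each plaquette lies in one of them. Given the links in the
hyperplanes, the two halves are independent, and their laws are mirror images.
Thus $\mu$ is reflection positive. The event $\{r_x\ge\pi/16\}$ depends only on
the block of $x$, and reflections map it to the same event for the reflected
block. Since all sides of $\Lambda$ are even, the chessboard
estimate~\cite{FILS78,Bis09} states that
\[
 \mu\{A\subset B_{\pi/16}\}\le\mu\{B_{\pi/16}=\Lambda\}^{|A|/|\Lambda|}.
\]
By compactness, $|F_p|\ge\pi/16$ implies $N-\re\tr U_p\ge c$. A plaquette
belongs to $2^{d-2}$ blocks, so there is a $\gamma>0$ such that
$S\ge2\gamma|\Lambda|$ on $\{B_{\pi/16}=\Lambda\}$. On the other hand,
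$S\le\gamma|\Lambda|$ when all links lie in a suitable fixed neighbourhood of
the identity. If $q>0$ is its Haar measure, then
$Z\ge(q^d\e^{-\beta\gamma})^{|\Lambda|}$. Hence
$\mu\{B_{\pi/16}=\Lambda\}\le(q^{-d}\e^{-\beta\gamma})^{|\Lambda|}$, which
proves the claim for large $\beta$.
\qed

\subsection{Proof of Lemma~\ref{lem:primitive}}

In each direction, $Y$ contains $L^{d-3}>M$ disjoint coordinate circles, so one
of them avoids $X$. All periods of $w$ therefore vanish, and $w$ has an integer
primitive. This primitive is constant on each coordinate circle avoiding $X$.

Join two independent uniform points of $Y$ by changing one coordinate at a time.
Each of the $d-2$ circles used is uniformly distributed among those in its
direction, and meets $X$ with probability at most $M/L^{d-3}\le1/(2d)$. So all
of them avoid $X$ with probability greater than $1/2$. Hence some point is
joined in this way to a set $Y_0$ containing more than half of $Y$.

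The set $Y_0$ depends only on $X$, and every primitive is constant on it. Let
$\Gamma[w]$ be the primitive vanishing on $Y_0$. This choice is additive.
Uniqueness holds because two sets containing more than half of $Y$ intersect.
\qed

\subsection{Proof of Lemma~\ref{lem:stable}}

Write $F'=F(U')=F+\omega+2\pi\nu$ with $\nu$ integer, so that $m'-m=\dd\nu$. Let
$X=B_{\pi/4}(U)$, whose clusters have at most $M$ sites. On the block of a site
outside $X$, we have $|F+\omega|<\pi/3$. Thus $\nu$, $m$ and $m'$ are supported
in $X$, and $n(U')$ is defined. By additivity of $\Gamma$, both fluxes can be
computed by letting $\cC$ in~\eqref{eq:flux} range over the clusters of $X$.

For such a cluster, \eqref{eq:restrict} gives $m'|_\cC-m|_\cC=\dd(\nu|_\cC)$.
The function $\overline{\nu|_\cC}$ is nonzero at no more than $M<|Y|/2$ points.
Therefore
\[
 \Gamma\bigl[\,\overline{m'|_\cC}\,\bigr]-\Gamma\bigl[\,\overline{m|_\cC}\,\bigr]
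 =\overline{\nu|_\cC}\,.
\]
Summing over $\cC$, we obtain
$n_{ij}(U')-n_{ij}(U)=(\bar F'-\bar F)/2\pi-\bar\nu=\bar\omega/2\pi$.

If $U'$ is close to $U$, then $\theta(U')\equiv\theta(U)+\alpha$ modulo $2\pi$
for a small $1$-form $\alpha$. We can take $\omega=\dd\alpha$, for which
$\bar\omega=0$. Hence $n$ is locally constant on $\cG$.
\qed

{\small
\begin{thebibliography}{DKLP02}

\bibitem[Bis09]{Bis09} M.~Biskup, \emph{Reflection positivity and phase
transitions in lattice spin models}, in: Lecture Notes in Math. 1970, Springer,
2009.

\bibitem[BS83]{BS83} C.~Borgs and E.~Seiler, \emph{Lattice Yang--Mills theory at
nonzero temperature and the confinement problem}, Comm. Math. Phys. 91 (1983).

\bibitem[Cha18]{Cha18} S.~Chatterjee, \emph{Yang--Mills for probabilists},
arXiv:1803.01950.

\bibitem[Cha26]{Cha26} S.~Chatterjee, \emph{A short proof of confinement in
three-dimensional lattice gauge theories with a central $U(1)$},
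arXiv:2602.00436.

\bibitem[COS24]{COS24} P.~Caputo, S.~Ott and A.~Shapira, \emph{Relaxation time
and topology in 1D $O(N)$ models}, preprint, 2024.

\bibitem[CS21]{CS21} C.~Cosco and A.~Shapira, \emph{Topologically induced
metastability in a periodic XY chain}, J. Math. Phys. 62 (2021).

\bibitem[DF80]{DF80} B.~Durhuus and J.~Fr\"ohlich, \emph{A connection between
$\nu$-dimensional Yang--Mills theory and $(\nu-1)$-dimensional, non-linear
$\sigma$-models}, Comm. Math. Phys. 75 (1980).

\bibitem[Dir55]{Dir55} P.~A.~M.~Dirac, \emph{Gauge-invariant formulation of
quantum electrodynamics}, Canad. J. Phys. 33 (1955).

\bibitem[DKLP02]{DKLP02} E.~Dennis, A.~Kitaev, A.~Landahl and J.~Preskill,
\emph{Topological quantum memory}, J. Math. Phys. 43 (2002).

\bibitem[DT80]{DT80} T.~DeGrand and D.~Toussaint, \emph{Topological excitations
and Monte Carlo simulation of abelian gauge theory}, Phys. Rev. D 22 (1980).

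\bibitem[FILS78]{FILS78} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb and B.~Simon,
\emph{Phase transitions and reflection positivity. I}, Comm. Math. Phys. 62
(1978).

\bibitem[FM99]{FM99} J.~Fr\"ohlich and P.~A.~Marchetti, \emph{Gauge-invariant
charged, monopole and dyon fields in gauge theories}, Nuclear Phys. B 551
(1999).

\bibitem[FOT11]{FOT} M.~Fukushima, Y.~Oshima and M.~Takeda, \emph{Dirichlet
forms and symmetric Markov processes}, 2nd ed., de Gruyter, 2011.

\bibitem[Fr\"o79]{Fro79} J.~Fr\"ohlich, \emph{Confinement in $\Z_n$ lattice
gauge theories implies confinement in $SU(n)$ lattice Higgs theories}, Phys.
Lett. B 83 (1979).

\bibitem[FS82]{FS82} J.~Fr\"ohlich and T.~Spencer, \emph{Massless phases and
symmetry restoration in abelian gauge theories and spin systems}, Comm. Math.
Phys. 83 (1982).

\bibitem[FSS76]{FSS76} J.~Fr\"ohlich, B.~Simon and T.~Spencer, \emph{Infrared
bounds, phase transitions and continuous symmetry breaking}, Comm. Math. Phys.
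50 (1976).

\bibitem[GJJ$^+$85]{GJJ85} V.~Gr\"osch, K.~Jansen, J.~Jers\'ak, C.~B.~Lang,
T.~Neuhaus and C.~Rebbi, \emph{Monopoles and Dirac sheets in compact $U(1)$
lattice gauge theory}, Phys. Lett. B 162 (1985).

\bibitem[GS23]{GS23} C.~Garban and A.~Sep\'ulveda, \emph{Improved spin-wave
estimate for Wilson loops in $U(1)$ lattice gauge theory}, Int. Math. Res. Not.
(2023).

\bibitem[Gut80]{Gut80} A.~H.~Guth, \emph{Existence proof of a nonconfining phase
in four-dimensional $U(1)$ lattice gauge theory}, Phys. Rev. D 21 (1980).

\bibitem[KP13]{KP13} A.~A.~Kovalev and L.~P.~Pryadko, \emph{Fault tolerance of
quantum low-density parity check codes with sublinear distance scaling}, Phys.
Rev. A 87 (2013).

\bibitem[K\"un82]{Kun82} H.~K\"unsch, \emph{Decay of correlations under
Dobrushin's uniqueness condition and its applications}, Comm. Math. Phys. 84
(1982).

\bibitem[Mal26]{Mal26} A.~Malacan, \emph{Slow and rapid mixing in $\Z_2$
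hyperlattice gauge theory}, arXiv:2611.19051.

\bibitem[OS78]{OS78} K.~Osterwalder and E.~Seiler, \emph{Gauge field theories on
a lattice}, Ann. Physics 110 (1978).

\bibitem[Pfi81]{Pfi81} C.-E.~Pfister, \emph{On the symmetry of the Gibbs states
in two dimensional lattice systems}, Comm. Math. Phys. 79 (1981).

\bibitem[SPKL26]{SPKL26} C.~Stahl, B.~Placke, V.~Khemani and Y.~Li, \emph{Slow
mixing and emergent one-form symmetries in three-dimensional $\Z_2$ gauge
theory}, arXiv:2601.06010.

\bibitem[SZZ22]{SZZ23} H.~Shen, R.~Zhu and X.~Zhu, \emph{A stochastic analysis
approach to lattice Yang--Mills at strong coupling}, arXiv:2204.12737.

\bibitem[Tho26]{Tho26} R.~Thorngren, \emph{Perturbatively stable self-correcting
classical memory from gauge averaging}, arXiv:2607.20605.

\bibitem[Tom26]{Tom26} T.~S.~Tomar, \emph{Area law for three-dimensional $U(1)$
lattice gauge theory with the Wilson action at every coupling},
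arXiv:2611.38488.

\bibitem[TY85]{TY85} E.~T.~Tomboulis and L.~G.~Yaffe, \emph{Finite temperature
$SU(2)$ lattice gauge theory}, Comm. Math. Phys. 100 (1985).

\end{thebibliography}}

\end{document}
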